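# Higher Deligne–Lusztig characters are stable in every residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be an unramified elliptic maximal torus of a connected reductive group over a $p$-adic field. We prove that the higher Deligne–Lusztig characters of $T$, summed over the stable class of $T$, are stable. There is no hypothesis on $p$, on the residue field, on the depth or on the character. We also prove the corresponding endoscopic decomposition. For regular characters we obtain, for every $p$, minimal stable packets of supercuspidal representations. They satisfy the Kottwitz formula on elliptic elements.

## 1. Introduction

Chen [Che] expressed higher Deligne–Lusztig characters through two-variable Green functions and evaluated them at regular semisimple elements. A main purpose of these characters is to construct supercuspidal $L$-packets, and the basic property required of an $L$-packet is stability. We prove it for all $p$.

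### 1.1. Results

Let $k/\mathbb Q_p$ be a finite extension with integers $\mathcal O$, uniformiser $\varpi$, residue field $\mathbb F_q$ and absolute Galois group $\Gamma$. Let $k_n$ be its unramified extension of degree $n$. Let $\breve k$ be the completed maximal unramified extension, with Frobenius $F$.

Let $G$ be a connected reductive $k$-group with an unramified elliptic maximal torus $T$, absolute Weyl group $W$ and dual group $\hat G$. Then $T(k)=A\times T(\mathcal O)$, where $A=\{z(\varpi):z\in X_*(T)^\Gamma\}$ is central. The apartment of $T$ in the reduced building has a unique $F$-fixed point $x$. Let $K\subset G(k)$ be its parahoric subgroup.

Higher Deligne–Lusztig theory [Lu, CI] attaches to each smooth character $\theta$ of $T(k)$ a virtual character $R^\theta$ of $AK$. We recall it in §2; as in [LNY2], we use a convex Borel subgroup. We extend $R^\theta$ by zero to $G(k)$.

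For basic $b\in G(\breve k)$, let $G_b$ be the inner form with Frobenius $\mathrm{Ad}(b)F$. By [Ko], the basic $F$-conjugacy classes are indexed by $\pi_1(G)_\Gamma$. For a torus $S$, the $F$-conjugacy classes of $S(\breve k)$ form the group $\Lambda_S=X_*(S)_\Gamma$.

Let $\mathcal P$ be the set of pairs $(b,\gamma)$, with $b$ basic and $\gamma\in G_b(k)$ elliptic and strongly regular, modulo
$$(b,\gamma)\sim(ybF(y)^{-1},y\gamma y^{-1}),\qquad y\in G(\breve k).$$
Let $S\subset G_b$ be the centraliser of $\gamma$. If $s\in S(\breve k)$ represents $\nu\in\Lambda_S$, put $\nu*(b,\gamma)=(sb,\gamma)$. These pairs form a $\Lambda_S$-torsor, the *stable class* of $(b,\gamma)$. For fixed $b$ this is ordinary stable conjugacy.

For $\lambda\in X_*(T)$, the element $b_\lambda=\lambda(\varpi)$ is basic, and $T$ is a torus of $G_\lambda=G_{b_\lambda}$. We obtain $K_\lambda$ and $R^\theta_\lambda$ as above. Define a function $\Theta_\lambda$ on $\mathcal P$ by the orbital integrals
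$$\Theta_\lambda(b_\lambda,\gamma)=\sum_{g\in G_\lambda(k)/AK_\lambda}R_\lambda^\theta(g^{-1}\gamma g),$$
and by $\Theta_\lambda(b,\gamma)=0$ if $b$ is not $F$-conjugate to $b_\lambda$. It depends only on the class of $\lambda$ in $\Lambda_T$. The fibre $\Lambda_b$ of $\Lambda_T\to\pi_1(G)_\Gamma$ over $b$ is finite. It indexes the rational classes in a stable class of embeddings $T\to G_b$.

**Theorem A (stability).** *Let $\theta$ be any smooth character of $T(k)$.*

1. *The function $\sum_{\lambda\in\Lambda_T}\Theta_\lambda$ is constant on every stable class in $\mathcal P$.*
2. *Let $s\in\hat T^\Gamma=\mathrm{Hom}(\Lambda_T,\mathbb C^\times)$, and let $P\in\mathcal P$ have centraliser $S$. Then $\nu\mapsto\sum_\lambda s(\lambda)\Theta_\lambda(\nu*P)$ is a linear combination of characters $s'\in\hat S^\Gamma$ that are $\hat G$-conjugate to $s$.*
3. *The orbital integrals of $R_\lambda^\theta$ vanish at non-elliptic strongly regular elements.*

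Thus the orbital integrals of $\sum_{\lambda\in\Lambda_b}R_\lambda^\theta/\mathrm{vol}(K_\lambda)$ are constant on all strongly regular stable classes of $G_b(k)$. By Fourier inversion in $\theta$, the same holds for the two-variable Green functions, defined as in [Che].

For an algebraic representation $V$ of $\hat G$, let $m_V(\nu)$ be the multiplicity of the weight $\nu$. Let $V_\mu$ be the irreducible representation of highest weight $\mu$. Let $\mathrm{Mant}_\mu$ be the map on Grothendieck groups given by the cohomology of local shtuka spaces (see §5).

**Theorem B (packets).** *Suppose that $\theta$ has trivial stabiliser in $W^F$.*

1. *There are signs $\varepsilon_\lambda$ such that $\pi_\lambda=\operatorname{c-Ind}_{AK_\lambda}^{G_\lambda(k)}\varepsilon_\lambda R^\theta_\lambda$ is irreducible and supercuspidal. The representations $\pi_\lambda$ of $G_b(k)$, for $\lambda\in\Lambda_b$, are pairwise inequivalent.*
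2. *The sign $(-1)^{\mathrm{rk}_kG_\lambda}\varepsilon_\lambda$ and the ratio of formal degrees $\deg\pi_\lambda/\deg\mathrm{St}_{G_\lambda}$ are independent of $\lambda\in\Lambda_T$.*
3. *The character of $\bigoplus_{\lambda\in\Lambda_b}\pi_\lambda$ is a stable distribution on $G_b(k)$. Up to scalars it is the only stable linear combination of the characters of these $\pi_\lambda$.*
4. *The virtual representations $\mathrm{Mant}_\mu(\pi_\lambda)$ and $\sum_{\nu\in X_*(T)}m_{V_\mu}(\nu)\,\pi_{\lambda-\nu}$ have the same character on elliptic strongly regular elements.*

The source of both theorems is the following identity. For a function $\Psi$ on $\mathcal P$ put
$$(\mathcal H_V\Psi)(P)=\sum_{\nu\in X_*(S)}m_V(\nu)\,\Psi(\nu*P).$$

**Theorem C.** *For all $\theta$, $\lambda$ and $V$,*
$$\mathcal H_V\Theta_\lambda=\sum_{\nu\in X_*(T)}m_V(\nu)\,\Theta_{\lambda-\nu}.$$

### 1.2. Previous results, and what is new

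In depth zero, stability was proved for large $p$ by DeBacker–Reeder [DR] and Kazhdan–Varshavsky [KV1]. Bezrukavnikov–Varshavsky [BV] weakened the restrictions on $p$.

In positive depth, DeBacker–Spice [DS] treated toral packets. Fintzen–Kaletha–Spice [FKS] proved stability and the endoscopic character identities for all regular supercuspidal packets when $p\ge(e+2)n$. Here $e$ is the ramification index of $k/\mathbb Q_p$ and $n$ is the dimension of a faithful representation of $G$. For $E_8$ this means $p\ge744$. For any fixed $p$ it excludes all sufficiently ramified fields. The Kottwitz formula of Hansen–Kaletha–Weinstein [HKW, Theorem 1.0.2] assumes these character identities.

For all $p$, Fu [Fu] and Kazhdan–Varshavsky [KV2] construct stable combinations and endoscopic decompositions inside the packet of an elliptic Fargues–Scholze parameter. To apply this to explicit representations one must know their parameters. Cotner–Feng [CF] address that question for representations from Yu's construction. We need no information about parameters.

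The scalar product formula for $R^\theta$ is due to Chan [Cha] when $\theta$ has a Howe factorisation. Liu–Nie–Yu [LNY1, LNY2] proved an intertwining formula for all $p$, and with it the irreducibility and supercuspidality in Theorem B(1). We need their formula for a larger class of varieties, and prove it by a different method in §4.

The new results are Theorems A, B(2)–(4) and C, with no restriction on $p$ or $q$. They cover $p=2$, bad primes, and characters without a Howe factorisation. Theorems A and C also cover singular characters.

We do not identify the sums in Theorem A(2) with Langlands–Shelstad transfers from endoscopic groups. We do not determine the Weil group action in Theorem B(4), and we do not treat local function fields.

### 1.3. Method

Suppose first that the depth-zero part of $\theta$ is generic. By [HKW], the difference of the two sides of Theorem C is a virtual character, and its squared norm is an integer. The difference vanishes on very regular elements, which carry all but $O(1/q)$ of the norm of $\Theta_\lambda$. So it is zero for large $q$. An uncertainty principle then removes genericity. Finally, a congruence modulo $\ell$ between $k$ and $k_\ell$ removes the condition on $q$.

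Several ideas are borrowed. Estimates on very regular elements come from Henniart and Chan–Oi [CO]. The latter, following Lusztig, also pass from regular to arbitrary characters. The formula of [HKW] was applied to stability in [Fu, KV2], and base change of prime degree is used in [CF]. Section 3 adapts the parahoric induction of Dat [Da] and Crisp–Meir–Onn [CMO]. Section 4 adapts the Shintani descent identity of [DM].

## 2. The varieties

Fix an integer $r\ge0$ that is at least the depth of $\theta$. Put $\breve K=G(\breve k)_{x,0}$ and $\mathbb G=\breve K/G(\breve k)_{x,r+}$. We view $\mathbb G$ as a connected algebraic group over $\overline{\mathbb F}_q$ with Frobenius $F$. Then $\mathbb G^F=K/K_{r+}$.

Borel subgroups $B=TU$ are taken over $\breve k$ and contain $T$. We write $\Phi(B)$ for the roots of $B$ and $B^-$ for its opposite. Let $\mathbb T$ and $\mathbb U$ be the images of $T\cap\breve K$ and $U\cap\breve K$ in $\mathbb G$.

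We have $\mathbb T=\mathbb T_0\times\mathbb T_+$, a torus times a unipotent group, and correspondingly $\theta=\theta_0\theta_+$ on $\mathbb T^F$. We identify $\mathbb T_0$ with the prime-to-$p$ torsion of $T(\breve k)$. For a compact element $g$, let $g_0$ be its part of finite order prime to $p$.

### 2.1. Galleries

Say that $B'$ lies *between* $B$ and $B''$ if $\Phi(B)\cap\Phi(B'')\subset\Phi(B')$. Equivalently, $\Phi(B')\subset\Phi(B)\cup\Phi(B'')$. Two finite sequences of Borel subgroups are *equivalent* if they are related by inserting and deleting terms that lie between their neighbours.

A *gallery* is a sequence $(B_0,\dots,B_m)$ with $m\ge1$ and $B_m=FB_0$. We prolong it by $B_{i+m}=FB_i$. It is *good* if some $(B_0,\dots,B_N)$ is equivalent to a sequence beginning with $B_0,B_0^-$. Put
$$X=\{(h_i\mathbb U_i)_{0\le i\le m}:\ h_{i-1}^{-1}h_i\in\mathbb U_{i-1}\mathbb U_i,\ \ h_m\mathbb U_m=F(h_0\mathbb U_0)\}.$$
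An element $(g,t)\in\mathbb G^F\times\mathbb T^F$ acts by $h_i\mapsto gh_it^{-1}$. Let $L(g,t)\in\mathbb Z$ be its Lefschetz number on $H_c^*(X)$. Set
$$R^\theta(g)=|\mathbb T^F|^{-1}\sum_{t\in\mathbb T^F}\theta(t)L(g,t).$$
We inflate this to $K$ and let $A$ act by $\theta$. For the gallery $(B,FB)$ this is the usual higher Deligne–Lusztig character. Chen's Green function is $L(u,\tau^{-1})/|\mathbb T^F|$, with $u$ and $\tau$ unipotent.

Convex Borel subgroups exist by [NTY]. The only property we use is this: if $B$ is convex and $D_i=\Phi(B)\cap\dots\cap\Phi(F^iB)$, then $\Phi(B)\smallsetminus D_i$ is closed under addition of roots.

**Lemma 2.1.** *If $B$ is convex, then $(B,FB)$ is good.*

*Proof.* Both $D_i$ and its complement in $\Phi(B)$ are closed. So there is a Borel subgroup $C_i$ with $\Phi(C_i)\cap\Phi(B)=D_i$. We have $C_1=B_1$. By ellipticity, $C_i=B^-$ for large $i$.

Since $D_{i+1}\subset\Phi(B_1)$, the group $B_1$ lies between $B_0$ and $C_{i+1}$. A root in $FD_i$ either lies in $D_{i+1}$ or has its negative in $\Phi(B)\smallsetminus D_{i+1}$. So $C_{i+1}$ lies between $B_1$ and $FC_i$. Hence $(B_0,B_1,FC_i)$ is equivalent to $(B_0,C_{i+1},FC_i)$. By induction, $(B_0,\dots,B_i)$ is equivalent to a sequence beginning with $B_0,C_i$. ∎

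From now on all galleries are good. We prove the theorems for every good gallery, using the same one for all $G_\lambda$.

### 2.2. Lefschetz numbers

We call a prime $\ell$ *auxiliary* if it is large and $\ell-1$ is sufficiently divisible, in terms of the data already fixed. There are infinitely many such primes. Passing to $k_\ell$ replaces $q$ by $q^\ell$. It does not change the image of the Galois group on the cocharacter lattices of the finitely many tori under discussion. Over $k_\ell$ we use the good gallery $(B_0,\dots,B_{\ell m})$, and we mark the resulting objects by $(\ell)$.

A semisimple element $\gamma$, compact modulo the centre, is *very regular* if $\alpha(\gamma)-1$ is a unit for every root $\alpha$. For compact $\gamma$ this depends only on $\gamma_0$.

**Lemma 2.2.** *Let $g\in K$ and $t\in\mathbb T^F$.*

(a) *If $L(g,t)\ne0$, then $g_0$ and $t_0$ are conjugate in $\breve K$.*

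(b) *If $g$ is very regular, then*
$$R^\theta(g)=\mathrm{Ind}_{\mathbb T^F}^{\mathbb G^F}\theta\,(g)=\sum_{h\in K/T(\mathcal O),\ h^{-1}gh\in T}\theta(h^{-1}gh).$$

(c) *For auxiliary $\ell$, the function $L^{(\ell)}$ is $F$-invariant, and $L^{(\ell)}(g,t)\equiv L(g,t)\pmod\ell$.*

For $m=1$, parts (a) and (b) are contained in the character formulas of [Che, CI].

*Proof.* By [DL, Theorem 3.2], $L(g,t)$ can be computed on the fixed locus of $(g_0,t_0)$. A fixed point satisfies $h_i^{-1}g_0h_i\in t_0\mathbb U_i$.

(a) A conjugate of $g_0$ lies in $t_0Q$, where $Q$ is the pro-unipotent preimage of $\mathbb U_0$ in $\breve K$. Every element of $t_0Q$ of finite order prime to $p$ is $Q$-conjugate to $t_0$.

(b) By (a) we may assume that $t$ is very regular. Each coset $h_i\mathbb U_i$ of a fixed point then has a unique representative with $h_i^{-1}g_0h_i=t_0$. The only element of $\mathbb U_{i-1}\mathbb U_i$ that commutes with $t_0$ is $1$. So these representatives are all equal, and they are $F$-fixed. Thus
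$$L(g,t)=\#\{h\in\mathbb G^F:h^{-1}gh=t\},$$
which gives the first equality. By successive approximation, every element of $tK_{r+}$ is conjugated into $T$ by an element of $K_{r+}$, unique modulo $T\cap K_{r+}$. This gives the second.

(c) Write the component of index $jm+i$ of a point of $X^{(\ell)}$ as $F^jz_{j,i}$. Up to universal homeomorphism, $X^{(\ell)}$ becomes the variety of families $(z_{j,i})$, with $j\in\mathbb Z/\ell$ and $0\le i\le m$, such that each row satisfies the relative position conditions and $z_{j,m}=Fz_{j+1,0}$.

The cyclic shift $\varsigma$ of the rows has order $\ell$ and fixed locus $X$. It conjugates the action of $(g',t')\in\mathbb G^{F^\ell}\times\mathbb T^{F^\ell}$ into that of $(Fg',Ft')$. This proves the invariance.

In particular $\varsigma$ commutes with $(g,t)$. The Lefschetz numbers of $(g,t)$ and $(g,t)\varsigma$ are therefore integers congruent modulo $\ell$. Since $\ell\nmid p|\mathbb G^F|$, the second equals $L(g,t)$ by [DL, Theorem 3.2]. ∎

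### 2.3. Generic characters

Let $d$ be the order of $F$ on $X_*(T)$, and let $N_n:T(k_n)\to T(k)$ be the norm. Call $\theta$, or $\theta_0$, *generic* if $\theta_0\circ N_d$ has trivial stabiliser in $W$. Then $\theta$ has trivial stabiliser in $W^F$. Also $\theta\circ N_n$ has trivial stabiliser in $W$ whenever $d\mid n$.

Below, "$q$ large" and $O(1/q)$ refer to constants that depend only on the root data with their $F$-actions, and on $V$ when it occurs. They do not depend on $r$, $\theta$ or the gallery.

**Lemma 2.3.** *The proportion of elements of $\mathbb T_0^F$ that are not very regular is $O(1/q)$. So is the proportion of characters $\theta_0$ that are not generic.*

*Proof.* By [DL, 5.2], $\mathbb T_0^F$ and its dual are the cokernels of $q\phi-1$ on $X_*(T)$ and $X^*(T)$. Here $\phi$ has finite order in each case. The first identification sends $\nu$ to $N_d(\nu(\zeta))$, for a generator $\zeta$ of $\mathbb F_{q^d}^\times$.

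For a $\phi$-invariant norm, $\|(q\phi-1)y\|\ge(q-1)\|y\|$. So a fixed nonzero lattice vector has order at least $c(q-1)$ in the cokernel, with $c>0$. Apply this to each root, and to one nonzero vector $w\nu-\nu$ for each $w\ne1$. ∎

**Lemma 2.4.** *Let $M_1,M_2$ be finite abelian groups. Let $\Delta:M_1\times M_2\to\mathbb C$ be supported on a union of $N$ cosets of subgroups $C_1,\dots,C_N$, each of which meets $M_1$ and $M_2$ trivially. Let $Y_i\subset\hat M_i$ have density greater than $1-2^{-N-1}$. If $\hat\Delta$ vanishes on $Y_1\times Y_2$, then $\Delta=0$.*

Taking $M_2=1$ gives a statement about functions supported on $N$ points.

*Proof.* Fix a character $\eta$ of $M_1\times M_2$. Choose $\chi_j\in C_j^\perp$ independently and uniformly. Each $C_j^\perp$ maps onto $\hat M_1$ and onto $\hat M_2$. So for nonempty $J$, each component of $\eta\prod_{j\in J}\chi_j$ is uniformly distributed. Some choice therefore puts all these characters in $Y_1\times Y_2$.

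Let $c_j$ be the value of $\chi_j$ on the $j$-th coset. Then $\Delta\prod_j(1-\chi_j/c_j)=0$. Multiply by $\eta$, sum over the group and expand. This gives $\hat\Delta(\eta)=0$. ∎

## 3. Representations over a splitting field

In this section $E=k_n$, $S$ is an $E$-split maximal torus of $G$, and all groups are groups of $E$-points. Borel subgroups $B=SU$ contain $S$. Put $S^0=S(\mathcal O_E)$.

For a nonempty bounded subset $\Omega$ of the apartment of $S$, let $H=G_\Omega$ be the intersection of the parahoric subgroups of its points. Write $U_H=U\cap H$ and $W_H=N_H(S)/S^0\subset W$. We use these facts from Bruhat–Tits theory [KP].

* $H$ has a smooth connected integral model, and it acts transitively on the apartments containing $\Omega$.
* $U_H$ is the product of its root subgroups in any order. If $\Omega$ contains an alcove, then $H=U_HS^0U_H^-$.
* Let $I\supset U_H$ be the preimage of the Borel subgroup that $B$ defines in the reductive quotient of $H$. Then $I=G_{\Omega\cup C}$ for an alcove $C$. For every $B'=SU'$ we have $H=\bigsqcup_{w\in W_H}U'_HwI$.

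For a smooth character $\chi$ of $S^0$, let $e_B=e_B^\chi$ be the probability Haar measure on $S^0U_H$ multiplied by $\chi^{-1}$. On a unitary representation of $H$ it acts as the orthogonal projection onto the $\chi$-eigenspace of $S^0U_H$. The measure $e_Be_{B^-}$ is nonzero, because multiplication is injective on $U\times S\times U^-$.

If $B'$ lies between $B$ and $B''$, then $U'_H=(U'_H\cap U)(U'_H\cap U'')$. Hence
$$e_Be_{B'}e_{B''}=e_Be_{B''}.\tag{1}$$
All characters in this section have trivial stabiliser in $W$.

**Lemma 3.1.** *There is a unique irreducible smooth representation $\rho_{H,\chi}$ of $H$ on which $e_Be_{B^-}\ne0$. It has these properties.*

(a) *It is independent of $B$, and it equals $\mathrm{Ind}_I^H\rho_{I,\chi}$.*

(b) *For every $B'$, the space $e_{B'}^{\chi'}\rho_{H,\chi}$ has dimension $1$ if $\chi'\in W_H\chi$, and is zero otherwise.*

*In particular, $\rho_{H,\chi}\cong\rho_{H,\chi'}$ if and only if $\chi'\in W_H\chi$.*

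*Proof.* Suppose first that $\Omega$ contains an alcove, so that $I=H$ and $W_H=1$. For $h\in H$, the measure $e_B^\chi he_{B^-}^{\chi'}$ is a multiple of $e_B^\chi e_{B^-}^{\chi'}$. The latter is nonzero exactly when $\chi=\chi'$. Decomposing the group algebras of the finite quotients of $H$ gives
$$\sum_{\rho\ \mathrm{irreducible}}\dim e_B^\chi\rho\cdot\dim e_{B^-}^{\chi'}\rho=\delta_{\chi,\chi'}.\tag{2}$$
This proves existence and uniqueness. Every $B'$ lies between $B$ and $B^-$, so (1) shows that $e_{B'}\rho_{H,\chi}\ne0$ for all $B'$. Applying (2) to each $B'$ gives (a) and (b).

In general, put $\rho=\mathrm{Ind}_I^H\rho_{I,\chi}$. By the Bruhat decomposition and Mackey's formula,
$$e_{B'}^{\chi'}\rho\cong\bigoplus_{w\in W_H}e_{B'}^{\chi'}\rho_{wIw^{-1},w\chi},$$
where the idempotents on the right are those of $wIw^{-1}$. So $\rho$ satisfies (b). Since $\rho\subset\mathrm{Ind}_{S^0U_H}^H\chi$, the projection $e_B$ is nonzero on every constituent of $\rho$. Hence $\rho$ is irreducible.

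Indicating the group by a superscript, we have $e_B^He_{B^-}^H=e_B^Ie_{B^-}^Ie_{B^-}^H$. So an irreducible representation on which this measure is nonzero contains $\rho_{I,\chi}$, and therefore equals $\rho$.

Any two adjacent Borel subgroups are consecutive in some minimal chain from $B$ to $B^-$. By (1), their lines in $\rho$ are not orthogonal. Using (1) again, $e_{B'}e_{B''}\ne0$ on $\rho$ for all $B',B''$. Thus $\rho$ is independent of $B$. ∎

**Lemma 3.2.** *Let $H=G_x$. Let $B,B'$ be adjacent, with $\Phi(B)\smallsetminus\Phi(B')=\{\alpha\}$. Let $c$ be the conductor of $\chi\circ\alpha^\vee$. Put $j=0$ if $x$ lies on a wall for $\alpha$, and $j=1$ otherwise. Then $e_Be_{B'}e_B=q^{n(j-c)}e_B$ on $\rho_{H,\chi}$.*

*Proof.* We have $c\ge1$, because the reflection in $\alpha$ does not fix $\chi$. Parametrise the root subgroups of $H$ for $\pm\alpha$ as $u_+(\mathcal O_E)$ and $u_-(\varpi^j\mathcal O_E)$, so that
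$$u_-(y)u_+(a)=u_+(a/z)\,\alpha^\vee(z)^{-1}u_-(y/z),\qquad z=1+ay.\tag{3}$$
The measure $e_Be_{B'}e_B$ is the average of $e_Bu_-(y)e_B$ over $y\in\varpi^j\mathcal O_E$. By (3), for every unit $z\in1+y\mathcal O_E$,
$$e_Bu_-(y/z)e_B=\chi(\alpha^\vee(z))\,e_Bu_-(y)e_B.$$
So the elements $y$ of any given valuation less than $c$ contribute zero in total.

By (3), $J=S^0U_Hu_-(\varpi^c\mathcal O_E)$ is a group, and $\chi$ extends to a character of $J$ that is trivial on the root subgroups. Let $e_J$ be the idempotent of this character. Then $e_Be_{B'}e_B=q^{n(j-c)}e_J$. The left side is nonzero on the line $e_B\rho_{H,\chi}$, so $e_J=1$ there. ∎

**Lemma 3.3.** *Let $x,x'$ be any points of the apartment. Put $H=G_{\{x,x'\}}$, $W_x=W_{G_x}$ and $W_{x'}=W_{G_{x'}}$. Every irreducible representation of $H$ that occurs in both $\rho_{G_x,\chi}$ and $\rho_{G_{x'},\chi'}$ has the form $\rho_{H,\eta}$ with $\eta\in\Sigma:=W_x\chi\cap W_{x'}\chi'$.*

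*Proof.* Let $I,I'$ be the Iwahori subgroups of two alcoves of the apartment, and put $J=I\cap I'$. We first show that
$$\dim\mathrm{Hom}_J(\rho_{I,\eta},\rho_{I',\eta'})\le\delta_{\eta,\eta'}.\tag{4}$$
A regular vector joining the two alcoves determines a $B$ with $U_I\subset U_{I'}$ and $U^-_{I'}\subset U_I^-$. Then $I=JU_I^-$ and $I'=JU_{I'}$. So nonzero vectors $v\in e_{B^-}\rho_{I,\eta}$ and $v'\in e_B\rho_{I',\eta'}$ generate these representations over $J$. Since $J=U_JS^0U_J^-$, a $J$-map $f$ is determined by the inner product $(f(v),v')$. This vanishes unless $\eta=\eta'$, which proves (4).

Now write $\rho_{G_x,\chi}$ and $\rho_{G_{x'},\chi'}$ as induced from Iwahori subgroups $I$ and $I'$. Mackey's formula decomposes their $H$-homomorphisms according to the $H$-orbits on $G_x/I\times G_{x'}/I'$. This set consists of pairs of alcoves at $x$ and $x'$. Any such pair lies in an apartment, and that apartment contains $x$ and $x'$. So every orbit meets $W_x\times W_{x'}$. By (4),
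$$\dim\mathrm{Hom}_H(\rho_{G_x,\chi},\rho_{G_{x'},\chi'})\le|W_H\backslash\Sigma|.$$

For $\eta\in\Sigma$ we have $e_B^{G_x}e_{B^-}^{G_x}=e_B^{G_x}e_B^He_{B^-}^He_{B^-}^{G_x}$. So $\rho_{H,\eta}$ occurs in $\rho_{G_x,\eta}=\rho_{G_x,\chi}$, and likewise at $x'$. This gives $|W_H\backslash\Sigma|$ distinct common constituents. By the bound there are no others. ∎

## 4. Shintani descent and orthogonality

For a connected algebraic group $\mathbb H$ over $\mathbb F_q$, the Shintani correspondence is
$$g=aF^n(a)^{-1}\ \longleftrightarrow\ \delta=a^{-1}F(a).$$
It matches the conjugacy classes of $\mathbb H^F$ with the $F$-conjugacy classes of $\mathbb H^{F^n}$. It preserves inner products of class functions [DM] and is compatible with homomorphisms.

Let $\sigma$ have order $n$ and act on $\mathbb H^{F^n}$ by $F$. Extend each $F$-stable irreducible representation $\rho$ to $\mathbb H^{F^n}\rtimes\langle\sigma\rangle$. The functions $\delta\mapsto\mathrm{tr}(\delta\sigma\mid\rho)$ form an orthonormal basis of the $F$-class functions.

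Let $\theta$ be generic and let $d\mid n$. Put $\chi=\theta\circ N_n$, and let $\rho_n=\rho_{G_x,\chi}$ over $E=k_n$. The map $\mathbb U\times\mathbb T\times\mathbb U^-\to\mathbb G$ is injective, so $e_Be_{B^-}\ne0$ in $\mathbb C[\mathbb G^{F^n}]$. Hence $\rho_n$ factors through $\mathbb G^{F^n}$. It is $F$-stable, because it is independent of $B$.

**Proposition 4.1.** *For generic $\theta$, the virtual character $R^\theta$ is irreducible up to sign. For each multiple $n$ of $d$, it is proportional to $g\mapsto\overline{\mathrm{tr}(\delta\sigma\mid\rho_n)}$.*

*Proof.* The endomorphism $F^d$ acts on $X$. Put
$$\psi_n(g)=|\mathbb T^F|^{-1}\sum_t\theta(t)\,\#X^{(g,t)F^n}.$$
By the Lefschetz trace formula,
$$\psi_n=\sum_\omega\omega^{n/d}R_\omega,\qquad R^\theta=\sum_\omega R_\omega.\tag{5}$$
Here $\omega$ runs over the eigenvalues of $F^d$, viewed in $\mathbb C^\times$, and the $R_\omega$ are virtual characters independent of $n$.

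We now count the fixed points. Write $g=aF^n(a)^{-1}$ and $t=\tau F^n(\tau)^{-1}$ with $\tau\in\mathbb T$. Then $\epsilon=\tau F(\tau)^{-1}$ lies in $\mathbb T^{F^n}$ and has norm $t$. Every element of norm $t$ arises in this way.

Substitute $h_i\mathbb U_i=az_i\tau^{-1}$. The fixed points become the $F^n$-rational sequences $(z_i)$ that satisfy the relative position conditions and $z_m=\delta F(z_0)\epsilon$. Ignoring the last condition, the number of sequences with a given $z_0$ is
$$C_n=\prod_{i=1}^m\big[\mathbb U_{i-1}^{F^n}:(\mathbb U_{i-1}\cap\mathbb U_i)^{F^n}\big].$$
If $z_0=h\mathbb U_0$, these sequences are uniformly parametrised by $z_i=hu_0\cdots u_i\mathbb U_i$ with $u_i\in\mathbb U_i^{F^n}$. Let $\mathbf u$ be the probability distribution of $u_0\cdots u_m$. Then
$$\#X^{(g,t)F^n}=C_n\sum_{h\in\mathbb G^{F^n}}\mathbf u(h^{-1}\delta F(h)\epsilon).$$
Average over $\epsilon$ against $\chi$, and expand in the orthonormal basis. With $\mathbf e=e_{B_0}\cdots e_{B_m}$, we get
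$$\psi_n(g)=C_n\sum_h\mathbf e(h^{-1}\delta F(h))=C_n\sum_\rho\mathrm{tr}(\mathbf e\sigma\mid\rho)\,\overline{\mathrm{tr}(\delta\sigma\mid\rho)}.\tag{6}$$

We have $(\mathbf e\sigma)^N=e_{B_0}\cdots e_{B_{Nm}}\sigma^N$. For large $N$ this has the left factor $e_{B_0}e_{B_0^-}$, by (1) and goodness. So $\mathbf e\sigma$ is nilpotent on every $\rho\ne\rho_n$, and only $\rho_n$ contributes to (6).

On $\rho_n$, the image of $\mathbf e\sigma$ is the line $e_{B_0}\rho_n$. The conductors of the characters $\chi\circ\alpha^\vee$ are independent of $n$, since unramified norms are surjective on each step of the unit filtration. By (1) and Lemma 3.2, there is therefore an integer $f$, independent of $n$, with $\|\psi_n\|^2=q^{nf}$. Thus
$$\sum_{\omega,\omega'}(\omega\overline{\omega'})^j\langle R_\omega,R_{\omega'}\rangle=q^{jdf}\qquad\text{for all }j\ge1.$$

Let $M$ be the largest, or the smallest, value of $|\omega|$ with $R_\omega\ne0$. The coefficient of the exponential $(M^2)^j$ on the left is $\sum_{|\omega|=M}\|R_\omega\|^2$, which is positive. So in both cases $M^2=q^{df}$ and this coefficient is $1$. Hence exactly one $R_\omega$ is nonzero, and it has norm $1$. The proposition follows from (5) and (6). ∎

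Let $T'\subset G$ be a second unramified elliptic maximal torus, with its own level $r'$, good gallery and character $\theta'$. Put
$$\mathcal N=\{v\in K:vTv^{-1}=T'\}/T(\mathcal O).$$
This set is empty if $x\ne x'$.

**Theorem 4.2.** *For all $\theta,\theta'$ and all $q$,*
$$\langle R^\theta,R'^{\theta'}\rangle_{K\cap K'}=\#\{v\in\mathcal N:\theta'(vtv^{-1})=\theta(t)\text{ for all }t\in T(\mathcal O)\}.$$
*In particular, $R^\theta$ is independent of $r$ and of the good gallery.*

*Proof.* We may assume that $r\ge r'$. Let $\mathbb H$ be the quotient of $\breve K\cap\breve K'$ by a sufficiently deep Moy–Prasad subgroup at $x$. It is connected, and it maps to $\mathbb G$ and $\mathbb G'$.

*Step 1: both characters are generic and $x\ne x'$.* Choose an unramified maximal $k$-torus $S$ whose apartment contains $x$ and $x'$. Choose $E=k_n$ splitting $S$, $T$ and $T'$, and put $H=G_{\{x,x'\}}$ over $E$. By Proposition 4.1 and Shintani descent for $\mathbb H$, it suffices to show that $\rho_n$ and $\rho'_n$ have no common $F$-stable irreducible $H$-constituent.

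The torus $T$ is conjugate to $S$ under $G_x$, and $T'$ is conjugate to $S$ under $G_{x'}$. By Lemma 3.3, a common constituent has the form $\rho_{H,\eta}$, where $\eta={}^h\chi$ and $hTh^{-1}=S$.

Put $w=F(h)h^{-1}\in N_G(S)$. Then $F\eta=w\eta$. The action of $w^{-1}F$ on $X_*(S)$ is conjugate to that of $F$ on $X_*(T)$.

Suppose that $\rho_{H,\eta}$ is $F$-stable. By Lemma 3.1 and genericity, the image of $w$ in $W$ lies in $W_H$. Then $w^{-1}F$ fixes the nonzero vector $x'-x$. This contradicts the ellipticity of $T$.

*Step 2: both characters are generic, $x=x'$ and $q$ is large.* By Lemma 2.2(b) and Frobenius reciprocity, the very regular elements contribute
$$\sum_{v\in\mathcal N}\int_{T(\mathcal O)_{\rm vr}}\theta(t)\,\overline{\theta'(vtv^{-1})}\,dt$$
to the inner product. Here $dt$ has mass $1$ on $T(\mathcal O)$. By Lemma 2.3, this is the asserted value up to $O(1/q)$.

In particular, very regular elements contribute $1+O(1/q)$ to $\|R^\theta\|^2=1$, and likewise for $R'^{\theta'}$. By Cauchy–Schwarz, the other elements contribute $O(1/q)$ to the inner product. Both sides of the formula are integers, so they are equal.

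*Step 3: $q$ is large.* By Fourier inversion, the theorem for all $\theta,\theta'$ is equivalent to the vanishing on $\mathbb T^F\times\mathbb T'^F$ of
$$\Delta(t,t')=\sum_{h\in\mathbb H^F}L(h,t)L'(h,t')-|\mathbb H^F|\,|\mathbb T'^F|\,\#\{v\in\mathcal N:vtv^{-1}=t'\text{ in }\mathbb T'\}.$$
Suppose that $\Delta(t,t')\ne0$. By Lemma 2.2(a), $t_0$ and $t_0'$ are conjugate. So $t'_0=\varphi(t_0)$ for one of the $|W|$ isomorphisms $\varphi:T\to T'$ given by conjugation. The graph of each $\varphi$ cuts out a subgroup of $\mathbb T_0^F\times\mathbb T_0'^F$ that meets both factors trivially.

Take the Fourier transform of $\Delta$ in the unipotent variables, at any fixed pair of characters. Step 2 and Lemmas 2.3 and 2.4 show that the resulting function of $(t_0,t'_0)$ is zero.

*Step 4: $q$ is arbitrary.* For auxiliary $\ell$ we have $\Delta^{(\ell)}=0$. Fix $F$-fixed $t$ and $t'$. The group $\langle F\rangle\cong\mathbb Z/\ell$ acts on each finite set in the definition of $\Delta^{(\ell)}(t,t')$. The fixed points form the corresponding set over $k$; for $\mathcal N$ this uses Lang's theorem. With Lemma 2.2(c) we get $\Delta(t,t')\equiv0\pmod\ell$. This holds for infinitely many $\ell$, so $\Delta=0$. ∎

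**Proof of Theorem B(1).** By Theorem 4.2, $\varepsilon_\lambda R^\theta_\lambda$ is irreducible for some sign $\varepsilon_\lambda$. Apply the same theorem to $(T,\theta)$ and its conjugate by $g\in G_\lambda(k)$. If $g$ intertwines this representation, then some element of $K_\lambda g$ normalises $(T,\theta)$. Hence $g\in K_\lambda T(k)=AK_\lambda$. By the standard criterion [BH, 11.4], the compact induction is irreducible and supercuspidal.

Suppose that $\pi_\lambda\cong\pi_{\lambda'}$ as representations of $G_b(k)$. The same argument gives $y\in G(\breve k)$ that normalises $(T,\theta)$ and satisfies $yb_\lambda F(y)^{-1}=b_{\lambda'}$. Its image in $W$ lies in $W^F$ and fixes $\theta$. So $y\in T(\breve k)$, and $\lambda=\lambda'$ in $\Lambda_T$. ∎

## 5. Proof of Theorem C

We view the Harish-Chandra character $\Theta_\pi$ of a representation of $G_b(k)$ as a function on $\mathcal P$ supported over $b$. Fix an isomorphism between $\mathbb C$ and the coefficient field of étale cohomology. We use the following result, which is unconditional and holds for all $p$.

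**Theorem** ([HKW, Theorem 6.5.2], applied to the group $G_b$). *Let $b,b'$ be basic, with $[b']=[b]+\mu$ in $\pi_1(G)_\Gamma$. Let $\pi$ be a smooth representation of $G_{b'}(k)$ of finite length. Then $\mathrm{Mant}_\mu(\pi)$ is a finite-length virtual representation of $G_b(k)$, and on $\mathcal P$*
$$\Theta_{\mathrm{Mant}_\mu(\pi)}=\mathrm{sgn}(\mu)\,\mathcal H_{V_\mu}\Theta_\pi,\qquad \mathrm{sgn}(\mu)=(-1)^{\sum_{\alpha>0}\langle\alpha,\mu\rangle}.\tag{7}$$

The Kottwitz homomorphism $G(\breve k)\to\pi_1(G)$ is injective on $A$ and trivial on parahoric subgroups. After twisting by a character of $\pi_1(G)$, we may assume that $\theta|_A=1$. We may also assume that $V=V_\mu$. Put
$$\Xi=\sum_\nu m_V(\nu)\Theta_{\lambda-\nu},\qquad \mathcal D=\mathcal H_V\Theta_\lambda-\Xi.$$

### 5.1. Integrality

Give $\mathcal P/A$ the measure from the Weyl integration formula. Its pullback to an elliptic torus $S(k)/A$ is $|D(\gamma)|\,d\gamma$, where $D$ is the Weyl discriminant and $d\gamma$ has mass $1$.

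The maps $(b,\gamma)\mapsto(sb,\gamma)$ preserve $S(k)$ and $D$. So this measure is counting measure along each stable class, integrated against a measure on the set of stable classes. The operator $\mathcal H_V$ acts on each stable class by convolution. Hence on $L^2(\mathcal P/A)$,
$$\|\mathcal H_V\|\le\dim V,\qquad \mathcal H_V^*\mathcal H_V=\mathcal H_{V^*\otimes V}.\tag{8}$$
Also, $\mathcal H_V$ commutes with multiplication by the indicator function of the very regular set.

Let $\mathcal R$ be the group of functions on $\mathcal P$ generated by the irreducible characters of the groups $G_b(k)/A$. By (7), every $\mathcal H_V$ preserves $\mathcal R$. Indeed, $\mathcal H_V$ preserves $A$-invariance, so the constituents on which $A$ acts nontrivially contribute zero in total.

Suppose that $\theta$ has trivial stabiliser in $W^F$. By Theorem B(1), $\varepsilon_\lambda R_\lambda^\theta$ is a sum of matrix coefficients of the supercuspidal representation $\pi_\lambda$. By [HC1], its non-elliptic regular orbital integrals vanish, and $\Theta_\lambda=\varepsilon_\lambda\Theta_{\pi_\lambda}$ on $\mathcal P$. For an irreducible representation $\pi$ of $G_\lambda(k)/A$, the Weyl integration formula then gives
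$$\langle\Theta_\pi,\Theta_\lambda\rangle=\langle\pi|_{K_\lambda},R_\lambda^\theta\rangle\in\mathbb Z.$$
So the $\Theta_\lambda$ are orthonormal elements of $\mathcal R$, and they pair integrally with $\mathcal R$. By (8),
$$\|\mathcal D\|^2=\langle\mathcal H_{V^*\otimes V}\Theta_\lambda,\Theta_\lambda\rangle-2\langle\mathcal H_V\Theta_\lambda,\Xi\rangle+\langle\Xi,\Xi\rangle\in\mathbb Z.\tag{9}$$

### 5.2. Generic characters and large $q$

Let $P=(b,\gamma)$ with $\gamma$ very regular. Lemma 2.2(b) gives
$$\Theta_\lambda(P)=\sum_{t\in T(k),\ (b_\lambda,t)\sim P}\theta(t).\tag{10}$$
Fix $t\in T(k)$ that is $G(\breve k)$-conjugate to $\gamma$. Then $P\sim(b_\xi,t)$ for a unique $\xi\in\Lambda_T$. Expand $\mathcal H_V\Theta_\lambda(P)$ and $\Xi(P)$ by (10). In both, the term $\theta(t)$ has coefficient
$$\sum_{\nu\in X_*(T),\ \xi+\nu=\lambda\text{ in }\Lambda_T}m_V(\nu).$$
Hence $\mathcal D$ vanishes on the very regular set.

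Now let $\theta$ be generic. By (10) and Lemma 2.3, the very regular set contributes
$$\sum_{w\in N_{G_\lambda(k)}(T)/T(k)}\ \int_{T(\mathcal O)_{\rm vr}}\theta(t)\,\overline{\theta(wtw^{-1})}\,dt=1+O(1/q)$$
to $\|\Theta_\lambda\|^2=1$. So the restriction of each $\Theta_\lambda$ to the complement has squared norm $O(1/q)$. By (8), $\|\mathcal D\|^2=O(1/q)$. By (9), $\mathcal D=0$ for large $q$.

### 5.3. All characters and large $q$

Fix $P=(b,\gamma)$. If no $A$-translate of $\gamma$ is compact, every term of $\mathcal D(P)$ vanishes. So assume that $\gamma$ is compact.

For $t\in\mathbb T^F$, define integers $\Theta_\lambda(P;t)$ and $\mathcal D(P;t)$ by using $L(\cdot,t)$ in place of $R^\theta$. Then
$$\mathcal D(P)=|\mathbb T^F|^{-1}\sum_t\theta(t)\,\mathcal D(P;t).$$
By Lemma 2.2(a), $\mathcal D(P;t)=0$ unless $t_0$ is conjugate to $\gamma_0$. There are at most $|W|$ such $t_0$.

Fix $\theta_+$. The function $t_0\mapsto\sum_{t_+}\theta_+(t_+)\mathcal D(P;t_0t_+)$ is supported on at most $|W|$ points. By §5.2, its Fourier transform vanishes at every generic $\theta_0$. Lemmas 2.3 and 2.4 give $\mathcal D(P;t)=0$ for large $q$.

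### 5.4. All $q$

Let $\gamma\in G(k)$ be compact and strongly regular, but not necessarily elliptic. Let $S$ be its centraliser, and put $A_S=\{z(\varpi):z\in X_*(S)^\Gamma\}$. Extend $L(\cdot,t)$ from $K$ by zero. Its orbital integral is a positive multiple of the finite sum
$$\mathcal I(\gamma,t)=\sum_{g\in A_S\backslash G(k)/K}L(g^{-1}\gamma g,t).$$

**Lemma 5.1.** *For auxiliary $\ell$, we have $\mathcal I^{(\ell)}(\gamma,t)\equiv\mathcal I(\gamma,t)\pmod\ell$.*

*Proof.* The group $A_S$ is the same over $k_\ell$. By Lemma 2.2(c), $\langle F\rangle\cong\mathbb Z/\ell$ permutes the terms of $\mathcal I^{(\ell)}$ and preserves their values.

If the double coset of $g$ is fixed, then $F(g)K^{(\ell)}=agK^{(\ell)}$ for some $a\in A_S$. Then $a^\ell$ fixes $gK^{(\ell)}$. So $a^\ell$ is compact, and $a=1$. By Lang's theorem, $gK^{(\ell)}$ meets $G(k)$. Thus the fixed double cosets form $A_S\backslash G(k)/K$. Now apply Lemma 2.2(c) to each fixed term. ∎

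Return to $P=(b,\gamma)$, with $\gamma$ compact and with centraliser $S$. We may assume that $[b]+\mu=\lambda$ in $\pi_1(G)_\Gamma$, since otherwise all terms vanish.

Let $\ell$ be auxiliary. Then $\Lambda_S$ and $\Lambda_T$ are unchanged over $k_\ell$. Define the base change of $P$ by
$$P^{(\ell)}=\big(bF(b)\cdots F^{\ell-1}(b),\ \gamma\big).$$
On a torus, this operation multiplies the Kottwitz invariant by $\ell$. Hence $(\nu*P)^{(\ell)}=(\ell\nu)*P^{(\ell)}$, and $b_\xi$ is carried to the class of $b_{\ell\xi}$.

The tori $S$ and $T$ are elliptic and $V$ is irreducible. So all weights of $V$, in $X_*(S)$ or in $X_*(T)$, have the same Galois average, a rational central cocharacter. Since $\ell-1$ is sufficiently divisible, there is one central $z\in X_*(T)^\Gamma$ such that
$$\ell\nu=\nu+z\quad\text{in }\Lambda_S,\text{ respectively in }\Lambda_T,$$
for every weight $\nu$. As $z$ is central, $\Theta^{(\ell)}_{\xi+z}(z*P';t)=\Theta^{(\ell)}_\xi(P';t)$ for all $\xi$ and $P'$.

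Lemma 5.1, applied to $G_\lambda$ and to $G_{\lambda-\nu}$, now gives these congruences modulo $\ell$:
$$\Theta^{(\ell)}_{\ell\lambda-z}(\nu*P^{(\ell)};t)=\Theta^{(\ell)}_{\ell\lambda}\big((\nu*P)^{(\ell)};t\big)\equiv\Theta_\lambda(\nu*P;t),$$
$$\Theta^{(\ell)}_{\ell\lambda-z-\nu}(P^{(\ell)};t)=\Theta^{(\ell)}_{\ell(\lambda-\nu)}(P^{(\ell)};t)\equiv\Theta_{\lambda-\nu}(P;t).$$
By §5.3, the desired identity holds over $k_\ell$ for the index $\ell\lambda-z$. So the integer $\mathcal D(P;t)$ is divisible by infinitely many primes, and is zero. This proves Theorem C. ∎

## 6. Proofs of Theorems A and B

**Lemma 6.1.** *Let $S$ be an elliptic maximal torus of some $G_b$, and let $s\in\hat G$ be semisimple. Suppose that $f:\Lambda_S\to\mathbb C$ satisfies*
$$\sum_\nu m_V(\nu)f(\xi+\nu)=\mathrm{tr}(s\mid V)f(\xi)$$
*for all $V$ and $\xi$. Then $f$ is a linear combination of characters $s'\in\hat S^\Gamma$ that are conjugate to $s$.*

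*Proof.* Every central $z\in X_*(T)^\Gamma$ is the weight of a one-dimensional representation of $\hat G$. So $f(\xi+z)=z(s)f(\xi)$. These $z$ form a subgroup of finite index in $\Lambda_S$. Hence $f$ is a finite linear combination of characters $s'$. Each $s'$ that occurs satisfies $\mathrm{tr}(s'\mid V)=\mathrm{tr}(s\mid V)$ for all $V$, so it is conjugate to $s$. ∎

**Proof of Theorem A.** By Theorem C, $\sum_\lambda s(\lambda)\Theta_\lambda$ is an eigenfunction of every $\mathcal H_V$, with eigenvalue $\mathrm{tr}(s\mid V)$. Lemma 6.1 gives (2). The case $s=1$ gives (1).

For (3), we must show that $\mathcal I(\gamma,t)=0$ for non-elliptic compact $\gamma$, in each $G_\lambda$. By §5.1, its Fourier transform in $t$ vanishes at generic characters. The argument of §5.3 gives $\mathcal I(\gamma,t)=0$ for large $q$. Lemma 5.1 then gives it for all $q$. ∎

**Proof of Theorem B(2).** We use the local character expansion [HC2], together with Rogawski's evaluation of its constant term [Ro]. Let $\pi$ be an irreducible supercuspidal representation of $G_b(k)$, and let $Y$ be a regular elliptic element of the Lie algebra. For large $j$, there is a finite expansion
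$$\Theta_\pi(\exp\varpi^{2j}Y)=(-1)^{\mathrm{rk}_kG_{b,\rm der}}\frac{\deg\pi}{\deg\mathrm{St}_{G_b}}+\sum_{i>0}a_i(Y)\,q^{ij}.$$
Let $c(\lambda)$ be $\varepsilon_\lambda$ times the constant term for $\pi_\lambda$.

Evaluate Theorem C for $V=V_\mu$ at $(b_{\lambda-\mu},\exp\varpi^{2j}Y)$, with $Y\in\mathrm{Lie}\,T$ regular. Comparing constant terms gives
$$\dim V\cdot c(\lambda)=\sum_\nu m_V(\nu)\,c(\lambda-\nu).$$
Apply Lemma 6.1, with $s=1$, to $\lambda\mapsto c(-\lambda)$. It shows that $c$ is constant. Taking its sign and its absolute value gives (2).

**Proof of Theorem B(3).** By (2), $\varepsilon_\lambda$ is constant on $\Lambda_b$. So by Theorem A(1), $\sum_{\lambda\in\Lambda_b}\Theta_{\pi_\lambda}$ is stable on the elliptic set.

A linear combination of elliptic tempered characters that is stable on the elliptic set is a stable distribution ([Ar, Theorems 6.1 and 6.2]; see also [MW, Chapter XI]). Supercuspidal representations are elliptic tempered up to a twist. This proves stability.

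Conversely, suppose that $\Psi=\sum_{\lambda\in\Lambda_b}a_\lambda\Theta_\lambda$ is stable on $G_b(k)$. Let $V$ be the adjoint representation of $\hat G$. Its weights are trivial in $\pi_1(G)$, so $\mathcal H_V\Psi=\dim V\cdot\Psi$. By Theorem C and the linear independence of the $\Theta_\lambda$ (§5.1),
$$\dim V\cdot a_\lambda=\sum_\nu m_V(\nu)\,a_{\lambda+\nu}.$$
The coroot lattice acts transitively on the finite set $\Lambda_b$. The maximum principle, applied to the real and imaginary parts, shows that $a_\lambda$ is constant.

**Proof of Theorem B(4).** The Kottwitz signs satisfy $\mathrm{sgn}(\mu)=(-1)^{\mathrm{rk}_kG_\lambda-\mathrm{rk}_kG_{\lambda-\mu}}$ [HKW, Appendix A]. By (2), this equals $\varepsilon_\lambda\varepsilon_{\lambda-\nu}$ for every weight $\nu$ of $V_\mu$. Now combine (7) with Theorem C. ∎
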